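\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\loc}{\mathrm{loc}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\begin{document}
\sloppy

\title{Supra-convergence on unstructured meshes\\ for almost every velocity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the transport equation with a constant velocity on shape-regular quasi-uniform meshes that have no structure. The upwind discontinuous Galerkin scheme of degree $p$, which for $p=0$ is the basic finite-volume scheme, has the worst-case order $p+1/2$. We prove that on any given geometrically refined sequence of meshes its order is at least $p+1-1/(4p+4)$ for almost every velocity. The only additional hypothesis is a local damping condition. It holds automatically on barycentric dual meshes, and on all simplicial meshes of this class if the jumps are penalized. For the mass-lumped edge-based scheme with a fourth-order dissipation, the order rises from $5/4$ to $13/8$. Two-dimensional examples show that all these exponents are sharp.
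\end{abstract}

\section{Introduction}

Schemes for hyperbolic equations on unstructured meshes are usually more accurate than their truncation error suggests. Bakhvalov and Surnachev \cite{BS} explained this supra-convergence for meshes obtained by scaling a periodic pattern. There, a stable $p$-exact scheme without spurious steady modes has order $p+1$ if its leading truncation error has zero mean. Their estimate contains a constant $C_A$ that may grow with the size of the pattern. So it gives no rate for meshes without a pattern, which are the meshes used in practice.

Consider the equation $w_t+a\cdot\nabla w=0$ and the upwind discontinuous Galerkin (DG) scheme of degree $p$. On general meshes the known order is $p+1/2$ \cite{JP}. Counter-examples \cite{Pet,Ri08} show that it cannot be improved, although computations almost always give an order close to $p+1$. But in each counter-example the mesh is designed for a velocity known in advance.

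In this paper the mesh is chosen first and the velocity second. We determine how bad a mesh can be for many velocities at once. The resulting $L_2$ orders are as follows.

\begin{center}
\begin{tabular}{|l|c|c|}
\hline
Scheme & every velocity & almost every velocity\\
\hline
basic finite-volume & $1/2$ & $3/4$\\
DG of degree $1$ & $3/2$ & $15/8$\\
DG of degree $p$ & $p+1/2$ & $p+1-1/(4p+4)$\\
mass-lumped edge-based & $5/4$ & $13/8$\\
\hline
\end{tabular}
\end{center}

The orders in the last column are proved, up to an arbitrarily small loss, in every dimension $d\ge2$. The meshes need not have a pattern, be random, or be nested. Besides shape regularity and quasi-uniformity, we only require a damping condition that can be checked locally. We also construct meshes on which these orders are attained for almost all velocities in a given square. Thus supra-convergence is generic, but in general it stops slightly short of $p+1$.

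Section~\ref{s:hist} reviews earlier work. Section~\ref{s:schemes} defines the schemes, and Section~\ref{s:main} states the results. The central estimate, which concerns a differential equation with rough coefficients, is proved in Section~\ref{s:avg} and applied to the schemes in Section~\ref{s:proof}. The lower bounds are in Section~\ref{s:lower}.

\section{A historical overview}\label{s:hist}

i. The order $p+1/2$ for the DG scheme is due to Johnson and Pitk\"aranta \cite{JP}. Peterson \cite{Pet} showed its sharpness on meshes aligned with the flow. Richter \cite{Ri08} did so on meshes whose edges are all transversal to the flow, by directing the error into weakly damped modes. Our lower bounds use the same mechanism. Examples with the orders $5/4$ and $3/2$ for two edge-based schemes are reported in \cite[Section~2]{BS}.

ii. The order $p+1$ is known under structural assumptions. They include semi-uniform meshes \cite{Ri88}, meshes adapted to the flow \cite{CDG}, the uniform refinement of a fixed mesh for $p=0$ \cite{BGP05}, and periodic patterns \cite{BS,BS2}. The proofs in \cite{BGP05,BS,BS2} subtract a corrector from the error. We do the same, but we regularize the equation for the corrector, so $C_A$ does not appear.

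iii. Giles \cite{Gi} argued heuristically that conservation and the damping of short waves give the second order for a 1-exact scheme on an irregular mesh. Our edge-based scheme has both properties. The table shows what they yield if nothing else is known about the mesh.

iv. The closest result to ours is due to Bouche, Ghidaglia and Pascal \cite{BGP10}. They proved that on Peterson's mesh the basic scheme recovers the first order when the velocity is oblique. Their proof is an explicit computation for that mesh. We do not know an earlier result of this kind for general meshes.

v. The gain from integration over velocities has the same origin as in the averaging lemmas of kinetic theory \cite{GLPS}. Those lemmas do not apply here, since we average the square of the error and since the numerical viscosity is a rough term of leading order. We expand around a constant viscosity, as in Meyers' argument \cite{Me}. This expansion alone gives a small gain that depends on the mesh quality. The sharp exponent comes from an additional induction on scales.

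\section{Meshes and schemes}\label{s:schemes}

\subsection{General form}

Let $d\ge2$, and let $\Omega\subset\R^d\setminus\{0\}$ be a closed cube with edges parallel to the axes. For $a\in\Omega$ consider
\begin{equation}
w_t+a\cdot\nabla w=0,\quad x\in\R^d,\quad 0<t\le1,\qquad w(0,x)=w_0(x),
\end{equation}
where $w_0$ is 1-periodic in each coordinate. Complex data are treated by linearity.

A mesh with step $h\le1$ is a partition of $\R^d$ into closed polytopes $K_j$ that is invariant under integer translations. No shorter period is assumed. We fix a constant $C_*$. We require that $\operatorname{diam}K_j\le C_*h$ and that $K_j$ consist of at most $C_*$ simplices, each containing a ball of radius $h/C_*$. We write $j\sim k$ if $K_j\cap K_k\ne\emptyset$. By $O_j$ we denote a ball of radius $C_*h$ centered in $K_j$.

Let $P_p$ be the space of polynomials of degree at most $p$. For a function $v$ that coincides with $v_j\in P_p$ on each $K_j$ put
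$$
|v|_*^2=\sum_{j\sim k}\|v_j-v_k\|^2_{L_2(K_j)}.
$$
Sums and integrals are over one period for periodic functions and over $\R^d$ for compactly supported ones. The $L_2$ product and norm are $(\cdot,\cdot)$ and $\|\cdot\|$. The upwind form is
$$
B(u,v)=\sum_j\Big(-\int_{K_j}u\,a\cdot\nabla v+\int_{\partial K_j}(a\cdot n)\,u^{up}v\Big),
$$
where $n$ is the outer normal and $u^{up}$ is the upstream trace. Integration by parts gives
\begin{equation}\label{B}
B(u,v)=\sum_j\Big(\int_{K_j}(a\cdot\nabla u)v+\int_{\partial K_j}(a\cdot n)(u^{up}-u)v\Big)
\end{equation}
and $B(v,v)=\frac12\sum_\Gamma\int_\Gamma|a\cdot n|\,[v]^2$. Here $\Gamma$ runs over the faces and $[v]$ is the jump.

We allow an artificial dissipation $J=\sum_jJ_j$, which may be zero. The $J_j$ form a periodic family of symmetric nonnegative forms on piecewise polynomials, and they vanish on $P_p$. As forms in the $L_2(O_j)$ norm, they are bounded by $C_*/h$ and are Lipschitz in $a$ with the constant $C_*/h$.

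Put $A=B+J$. The schemes read: find a periodic $u(t)\in V$ such that
\begin{equation}\label{scheme}
(u_t,v)_h+A(u,v)=0\quad\text{for all periodic }v\in V,\qquad u(0)=\Pi w_0 .
\end{equation}
Since $A(v,v)\ge0$, they are stable. Hence changing $u(0)$ by $O(h^{p+1})$ does not affect the results.

\subsection{Basic finite-volume and DG schemes}

Here $V$ consists of all piecewise polynomials of degree at most $p$, where $p\ge0$. Further, $(\cdot,\cdot)_h=(\cdot,\cdot)$, and $\Pi$ is the $L_2$-projection. We call this scheme DG, including the case $p=0$.

\subsection{Edge-based scheme}

Here the mesh is conforming and simplicial, $p=1$, and $V$ consists of continuous piecewise linear functions. Let $\lambda_i$ be the hat function of the node $x_i$. Let $\lambda_i^*$ equal $(d+2)\lambda_i-1$ on the support of $\lambda_i$ and zero elsewhere. This is the usual dual basis, cf.\ \cite{Wo}. It satisfies $\int\lambda_i^*\lambda_k=\delta_{ik}\int\lambda_i$ and $\sum_i\lambda_i^*=1$. Put
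$$
(u,v)_h=\sum_iu(x_i)v(x_i)\int\lambda_i,\qquad \Pi g=\sum_i\lambda_i\,\frac{\int\lambda_i^*g}{\int\lambda_i}.
$$
We call this scheme EB. It is the central finite-volume scheme on barycentric control volumes \cite[Section~4.4]{BS} with the dissipation $J$. If $\bar v_j$ is the mean of $v$ over $K_j$, then
\begin{equation}\label{mass}
(g,v)-(\Pi g,v)_h=\Big(g,\,v-\sum_iv(x_i)\lambda_i^*\Big)=-(d+1)\sum_j\int_{K_j}g\,(v-\bar v_j).
\end{equation}

For both schemes, $\Pi$ is a projection onto $V\supset P_p$, and $\Pi^*$ reproduces $P_{p-1}$. Also, $\Pi g$ is determined by the moments of $g$ of degree at most $p$ on the cells.

\subsection{Damping condition}

\begin{assumption}\label{ass}
One of the following conditions holds for all $a\in\Omega$.

(a) The scheme is DG, and any two cells $j\sim k$ are joined by a chain of at most $C_*$ cells such that consecutive cells share a flat $(d-1)$-dimensional disc of radius $h/C_*$ with $|a\cdot n|\ge1/C_*$.

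(b) $|v|_*^2\le C_*h\,J(v,v)$ for all periodic and all compactly supported $v\in V$.
\end{assumption}

With a suitable $C_*$, this assumption holds in the following cases.

i. DG with $J=0$ on the barycentric dual of any shape-regular quasi-uniform simplicial mesh, for any $\Omega$. See Appendix~\ref{s:dual}.

ii. DG with $J=0$ on a conforming simplicial mesh whose faces are uniformly transversal to all $a\in\Omega$. Faces parallel to the flow are also allowed if they can be bypassed in a bounded number of steps.

iii. DG or EB on any conforming simplicial mesh of our class, for any $\Omega$, with
\begin{equation}\label{J}
J(u,v)=c_J\sum_\Gamma\sum_{k=0}^ph^{2k}\int_\Gamma[\partial_n^ku][\partial_n^kv],\qquad c_J>0.
\end{equation}
Indeed, these jumps control the difference of the two polynomials at a face, and touching simplices are joined through a bounded number of faces. For $p=0$ we get a flux of Lax--Friedrichs type. For EB only the gradient jumps remain \cite{BH}, and $J$ is a fourth-order dissipation.

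\section{Convergence rate}\label{s:main}

Put $m=p+1$. Let $s=m$ for DG and $s=1$ for EB. Denote
$$
\gamma_0=p+\frac{s}{2m},\qquad\gamma=\gamma_0+\frac12-\frac1{4m},\qquad \err(a)=\max_{0\le t\le1}\|u(t)-w(t)\| .
$$
Thus $\gamma_0$ and $\gamma$ are the orders in the two columns of the table.

\begin{theorem}\label{main}
Let Assumption~\ref{ass} hold and $w_0\in C^{p+3}$. Then for each $\epsilon>0$
$$
\Big(\int_\Omega\err(a)^2\,da\Big)^{1/2}\le C\,h^{\gamma-\epsilon}\,\|w_0\|_{C^{p+3}} .
$$
Besides, $\err(a)\le Ch^{\gamma_0}\|w_0\|_{C^{p+3}}$ for each $a\in\Omega$. The constant $C$ depends only on $d$, $p$, $\Omega$, $C_*$, $\epsilon$.
\end{theorem}

\begin{corollary}\label{cor}
Let a sequence of meshes with steps $h_n$ satisfy Assumption~\ref{ass} with the same $C_*$, and let $\sup_nh_{n+1}/h_n<1$. Then for almost every $a\in\Omega$ the following holds: for all $\epsilon>0$, $w_0\in C^{p+d+4}$ and $n$,
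$$
\err_n(a)\le C(a,\epsilon)\,h_n^{\gamma-\epsilon}\,\|w_0\|_{C^{p+d+4}} .
$$
\end{corollary}

\begin{theorem}\label{sharp}
Let $d=2$, $\Omega\subset(0,\infty)^2$, $w_0=\exp(2\pi ix_2)$, $h_n=2^{-n}$. Consider DG with any $p\ge0$ and $J=0$, or EB with the dissipation \eqref{J}. There exist $C_*$ and $c>0$ with the following properties.

1. On some sequence of meshes satisfying Assumption~\ref{ass}, $\err_n(a)\ge c\,h_n^\gamma$ for almost every $a\in\Omega$ and all $n\ge n(a)$.

2. For each $a\in\Omega$, on some such sequence $\err_n(a)\ge c\,h_n^{\gamma_0}$ for all large $n$.
\end{theorem}

The exponents have a simple meaning. The numerical viscosity leaves undamped the wave numbers up to $N=h^{-(2m-1)/(2m)}$. A truncation error with a wave vector $\xi$ of this size accumulates in time only if $|a\cdot\xi|\lesssim1$. For a fixed $\xi$, such velocities have measure $O(1/N)$. So the root mean square error should gain the factor $N^{-1/2}=h^{1/2-1/(4m)}$. The difficulty is that an irregular mesh couples all wave vectors, and this coupling is not small.

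\section{Averaging over velocities}\label{s:avg}

\subsection{Notation}

In this section, functions of $x\in\R^d$ are periodic unless stated otherwise. The period is at least one, and no constant depends on it. By $\|g\|$ we denote the root mean square of $g$. Fix $0<\alpha<1/2$. For $F=F(a,x)$ put
$$
\|F\|_0^2=\int_\Omega\|F(a)\|^2da,\qquad |F|_\loc=\sup_{a,x}\|F(a)\|_{L_2(|y-x|<1)},
$$
$$
\|F\|_\alpha^2=\|F\|_0^2+\sum_{i=1}^d\ \iint\limits_{a,\,a+te_i\in\Omega}\frac{\|F(a+te_i)-F(a)\|^2}{|t|^{1+2\alpha}}\,dt\,da .
$$
We identify Fourier multipliers in $x$ with their symbols. The tensor of derivatives of order $s$ is $D^s=(i\xi)^{\otimes s}$, and $D^{s*}$ is its adjoint.

Let $O_j$ be a periodic family of balls with bounded radii and bounded overlap. Let $\Cc=\sum_j\Cc_j$, where $\Cc_j=\Cc_j(a)$ is a periodic family of operators acting on tensor fields in $L_2(O_j)$. Assume that their norms and their Lipschitz constants in $a$ are uniformly bounded and that
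\begin{equation}\label{coer}
\operatorname{Re}(\Cc D^mU,D^mU)\ge c\,(D^mU,D^mU)
\end{equation}
for periodic and for compactly supported $U\in H^m$. For $R\ge2$ and any integer $1\le s\le m$ consider
\begin{equation}\label{model}
\sigma U+a\cdot\nabla U+D^{m*}\Cc D^mU=D^{s*}f,\qquad\sigma=R^{-2m}.
\end{equation}
By the Lax--Milgram lemma, it has a unique periodic solution in $H^m$.

\begin{proposition}\label{avg}
For each $\epsilon>0$,
$$
\|U\|_0\le C\,R^{\,2m-s-(2m-1)\alpha+\epsilon}\,\big(\|f\|_\alpha+|f|_\loc\big).
$$
Here $C$ depends only on $d,m,\Omega,\alpha,\epsilon$ and the bounds assumed for $\Cc$.
\end{proposition}

In the proof we switch the frequencies on from high to low and follow the $\|\cdot\|_\alpha$ norm of the slowly varying part of the flux. The main point is that increasing the length scale by a factor $L$ multiplies this norm by a constant independent of $L$.

\subsection{Multipliers}

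\begin{lemma}\label{mult}
(i) Suppose that for each $\xi$ the matrix $M(\xi,\cdot)$ has supremum and variation at most $1$ on each segment in $\Omega$ parallel to an axis. Then $\|MF\|_\alpha\le C\|F\|_\alpha$.

(ii) If $M(0,a)=0$ and $|M|\le\min\{1,\kappa|\xi|/|a\cdot\xi|\}$, then $\|MF\|_0\le C\kappa^\alpha\|F\|_\alpha$.

(iii) Let operators $Y(a)$ in $L_2$ have norm at most $1$ and Lipschitz constant at most $1/\kappa$. Then for $0<\theta\le1$
$$
\|YF\|_\alpha\le C\big(\|F\|_\alpha+(\theta\kappa)^{-\alpha}\|YF\|_0+\theta^{1-\alpha}\kappa^{-\alpha}\|F\|_0\big).
$$
\end{lemma}
\begin{proof}
By Parseval's identity, in (i) and (ii) we may fix $\xi$. We use Hardy's inequality on an interval $I$,
$$
\int_I|g(t)|^2|t-t_0|^{-2\alpha}dt\le C\|g\|^2_{H^\alpha(I)},
$$
which for $\alpha<1/2$ holds uniformly in $t_0\in\R$, see \cite[Chapter~1, \S11]{LM}. It shows that indicators of half-lines are uniformly bounded multipliers in $H^\alpha(I)$. A function of bounded variation is a constant plus a superposition of such indicators, so (i) follows.

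For (ii), choose $i$ with $|\xi_i|\ge|\xi|/\sqrt d$. On each line parallel to $e_i$ we have $|M|\le(\sqrt d\,\kappa/|a_i-t_0|)^\alpha$ with some $t_0$, and Hardy's inequality applies.

For (iii), split the integral in $t$ at $|t|=\theta\kappa$. For larger $|t|$, estimate the two terms of the increment separately. For smaller $|t|$, bound the increment of $YF$ by $\|F(a+te_i)-F(a)\|+|t|\kappa^{-1}\|F(a)\|$.
\end{proof}

We use only finitely many formulas for symbols. Their real and imaginary parts are semialgebraic in $\xi$, $a$ and all parameters. In a semialgebraic family of functions of one variable, the number of intervals of monotonicity is uniformly bounded \cite[Chapter~3]{vdD}. Hence by Lemma~\ref{mult}(i) each symbol below satisfies
\begin{equation}\label{semi}
\|MF\|_\alpha\le C\sup|M|\ \|F\|_\alpha
\end{equation}
with $C$ independent of the parameters.

\subsection{Truncated problems}

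Let $P$ be the orthogonal projection onto the closure of the range of $D^m$. Fix a large $\nu$ and put $Z=I-\Cc/\nu$. By \eqref{coer},
$$
\|PZP\|^2\le1-2c/\nu+C/\nu^2\le\rho^2\quad\text{for some }\rho\in(0,1),
$$
both in the periodic $L_2$ and in $L_2(\R^d)$. Denote
$$
z=\sigma+ia\cdot\xi+\nu|\xi|^{2m},\qquad G=\nu D^mz^{-1}D^{m*},\qquad\kappa_\ell=\ell^{1-2m}.
$$
Then $G=PGP$ and $|G|\le\min\{1,\nu|\xi|^{2m}/|a\cdot\xi|\}$. By Lemma~\ref{mult}(ii),
\begin{equation}\label{gain}
\|GF\|_0\le C\kappa_\ell^\alpha\|F\|_\alpha\quad\text{if the frequencies of $F$ lie in }|\xi|\le32/\ell .
\end{equation}

For $\ell\ge1$ let $\Lambda_\ell$ be the matrix that multiplies $a$ by $\ell^{2m}$ and the vectors orthogonal to $a$ by $\ell$. Fix a piecewise polynomial function $\vartheta\in C^{2d}$, $0\le\vartheta\le1$, that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put
$$
\varphi_\ell=\vartheta(|\Lambda_\ell\xi|),\qquad G_\ell=G(1-\varphi_\ell),\qquad T_\ell=\sum_{r\ge0}Z(G_\ell Z)^r .
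$$
We also allow $\ell=\infty$, with $\varphi_\infty=0$. The $r$-th term of the series has norm at most $C\rho^r$. On the support of $\varphi_\ell$, $\ell\ge2$, we have $|\xi|\le2/\ell$ and $\varphi_{\ell/2}=1$.

If $|\Lambda_\ell\xi|\ge1$, then $|a\cdot\xi|\ge c\ell^{-2m}$ or $|\xi|\ge c/\ell$. Therefore,
\begin{equation}\label{z}
|z|\ge c\,(|\xi|+1/\ell)^{2m}\qquad\text{if }|\Lambda_\ell\xi|\ge1\text{ or }\ell\ge R.
\end{equation}
Since $|\nabla_az|=|\xi|$ and $|\nabla_a\Lambda_\ell|\le C\ell^{2m}$, the operators $\varphi_\ell$ and $G_\ell$ are Lipschitz in $a$ with the constant $C/\kappa_\ell$. Estimating the series termwise, we get the same for $T_\ell$.

We call a symbol \emph{smooth at scale $\ell$} if its derivatives of order $0,\dots,2d$ with respect to $\zeta=\Lambda_\ell\xi$ are bounded. We have $|\partial_\zeta\xi|\le1/\ell$ and $|\partial_\zeta(a\cdot\xi)|\le C\ell^{-2m}$. So the $\zeta$-derivatives of $z$ of positive order are $O((|\xi|+1/\ell)^{2m})$. By \eqref{z}, $G_\ell$ is smooth at scale $\ell$ with uniform bounds. The same is true for $\varphi_{\ell/2}$.

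For $x\in\R^d$ denote
$$
\langle y\rangle=1+|\Lambda_\ell^{-1}(y-x)|,\qquad[g]_\ell(x)=(\det\Lambda_\ell)^{-1/2}\,\|\langle y\rangle^{-2d}g\|_{L_2(\R^d)}.
$$
This is a mean value of $g$ over a tube along the flow, and $[g]_\ell\le C|g|_\loc$.

\begin{lemma}\label{local}
(i) The operator $T_\ell$, any symbol that is smooth at scale $\ell$, and their adjoints are bounded in the norms $\|\langle y\rangle^{\pm2d}g\|_{L_2(\R^d)}$.

(ii) Let $M$ be smooth at scale $\ell$ and have bounded support in $\zeta$. Then its kernel $\check M$ satisfies $\|\langle y\rangle^{2d}\check M(x-y)\|_{L_2(\R^d)}\le C(\det\Lambda_\ell)^{-1/2}$, and $|Mg|\le C[g]_\ell$ pointwise.

The constants depend on the bounds for the symbol and its support, but not on $x$, $a$, $\ell$.
\end{lemma}
\begin{proof}
Consider iterated commutators, of order at most $2d$, with the components of $\Lambda_\ell^{-1}(y-x)$. For a multiplier they are given by its $\zeta$-derivatives. For $Z$ they are bounded, because on each $O_j$ these components differ from constants by $O(1)$.

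Move a monomial of degree at most $2d$ in these components through $Z(G_\ell Z)^r$. We get at most $(2r+2)^{2d}$ terms. In each of them at most $2d$ factors are replaced by commutators. Each unchanged $Z$ that stands between two unchanged $G_\ell$ may be replaced by $PZP$. So the norm of this product with the weight $\langle y\rangle^{2d}$ is at most $C(r+1)^{2d}\rho^r$, which is summable. The same argument applies to the adjoints, and the weight $\langle y\rangle^{-2d}$ follows by duality. On periodic functions this extension agrees with the periodic operator.

Statement (ii) follows from Plancherel's theorem and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Coupling between two scales}

Let $\ell\ge2$, $L\ge2$, $\ell'=L\ell$, $\kappa'=\kappa_{\ell'}$. Constants that depend on $L$ are denoted by $C_L$. Put
$$
\Theta=\varphi_{\ell/2}\,\big(1-\vartheta(\ell'|\xi|/8)\big),\qquad W=\varphi_{\ell'/2}\,T_{\ell'}\,\Theta .
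$$
The operator $W$ takes the frequencies $|\xi|\ge8/\ell'$ to the frequencies $|\xi|\le4/\ell'$. Its norm need not be small. However, $W$ is small outside a rare set of pairs $(a,x)$, and this gives the following estimate.

\begin{lemma}\label{rare}
For each $\delta>0$ there holds
$$
\|WF\|_0\le\delta\|F\|_0+C_{L,\delta}\,\kappa'^{\,\alpha}\sup_{a,x}|F| .
$$
\end{lemma}
\begin{proof}
Write $\Lambda=\Lambda_{\ell'}$, and use the weight $\langle y\rangle$ of scale $\ell'$. Let $k(x,\cdot)=\varphi_{\ell'/2}T_{\ell'}\check\Theta(\cdot-x)$. This is a matrix kernel such that $W^*g(x)=\int k(x,y)^*g(y)\,dy$. Define the periodic function
$$
b(a,x)=(\det\Lambda)^{1/2}\,\|k(x,\cdot)\|_{L_2(\R^d)} .
$$
The symbol $\Theta$ is smooth at scale $\ell'$ and has bounded support in $\zeta$, with bounds $C_L$. By Lemma~\ref{local}, $\|\langle y\rangle^{2d}k\|_{L_2(\R^d)}\le C_L(\det\Lambda)^{-1/2}$. Using the Cauchy--Schwarz inequality twice we get
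$$
|W^*g(x)|\le C_L\,b^{1/2}\,(\det\Lambda)^{-1/2}\|\langle y\rangle^{-d}g\|_{L_2(\R^d)} .
$$
The root mean square in $x$ of the product of the last two factors is at most $C\|g\|$. By duality,
\begin{equation}\label{Wb}
\|WF\|_0\le C_L\|b^{1/2}F\|_0 .
\end{equation}

Define $b_r$ like $b$, with $T_{\ell'}$ replaced by $T^{(r)}=Z(G_{\ell'}Z)^r$. Then $b\le\sum_rb_r$ and $b_r\le C_L\rho^r$ pointwise. We claim that also
\begin{equation}\label{br}
\|b_r\|_0\le C_L\,C^r\kappa'^{\,\alpha}.
\end{equation}
Apply Plancherel's theorem in $y$ and write the frequency as $\eta=\Lambda^{-1}\zeta$. This gives
$$
b_r(a,x)^2=(2\pi)^{-d}\int_{|\zeta|\le2^{2m+1}}|M_\zeta g_\zeta(a,x)|^2\,d\zeta,
$$
where $g_\zeta=e^{-i\eta\cdot x}\,T^{(r)*}\big(e^{i\eta\cdot x}I\big)$ is a periodic matrix function and
$$
M_\zeta(\xi,a)=\Theta(\xi+\eta,a)\,\varphi_{\ell'/2}(\eta,a).
$$

Fix $\zeta$. Then $\eta$ is a semialgebraic and uniformly Lipschitz function of $a$. The function $g_\zeta$ is obtained from the constant $I$ by applying $r+1$ operators $e^{-i\eta\cdot x}Z^*e^{i\eta\cdot x}$ and $r$ multipliers $G_{\ell'}(\xi+\eta,a)^*$. The former are bounded and Lipschitz in $a$, because the balls $O_j$ have bounded radii. So they are bounded in $\|\cdot\|_\alpha$ by Lemma~\ref{mult}(iii). The latter satisfy \eqref{semi}. Hence $\|g_\zeta\|_\alpha\le C^{r+1}$.

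On the support of $M_\zeta$ we have $|\xi|\ge4/\ell'$ and $|a\cdot\xi|\le C\ell^{-2m}$, and therefore $|a\cdot\xi|\le C_L\kappa'|\xi|$. Now \eqref{br} follows from Lemma~\ref{mult}(ii).

Given $\delta'>0$, choose $r_0=r_0(L,\delta')$ such that $b\le\delta'+b'$, where $b'=\sum_{r\le r_0}b_r$. Then $b^{1/2}\le\delta'^{\,1/2}+\delta'^{\,-1/2}b'$. It remains to use \eqref{Wb} and \eqref{br} with a small $\delta'$.
\end{proof}

\subsection{Induction on scales}

Let $s=m$ and $\|f\|_\alpha+|f|_\loc\le1$. The function $q_\ell=f+T_\ell G_\ell f$ solves $q_\ell=f+ZG_\ell q_\ell$. The solution of \eqref{model} is $U=z^{-1}D^{m*}q_\infty$. Subtracting the equations for two scales $\ell<\ell'\le\infty$ we obtain
\begin{equation}\label{step}
q_{\ell'}-q_\ell=T_{\ell'}\,G\,(\varphi_\ell-\varphi_{\ell'})\,q_\ell .
\end{equation}
Denote $X_\ell=\|\varphi_{\ell/2}\,q_\ell\|_\alpha$. By Lemma~\ref{mult}(iii), $X_2\le C$. By Lemma~\ref{local}(i), $[q_\ell]_\ell\le C$.

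\begin{lemma}\label{ind}
For $\ell\ge2$ and $L\ge2$ there holds $X_{L\ell}\le C_0X_\ell+C_L$, where $C_0$ does not depend on $L$.
\end{lemma}
\begin{proof}
Let $\vartheta'=\vartheta(\ell'|\xi|/16)$ and
$$
F_1=\vartheta'\,G(\varphi_\ell-\varphi_{\ell'})q_\ell,\qquad F_2=(1-\vartheta')\,G\varphi_\ell\,q_\ell .
$$
We have $(1-\vartheta')\varphi_{\ell'}=0$ and $\Theta F_2=F_2$. So \eqref{step} yields
$$
\varphi_{\ell'/2}\,q_{\ell'}=\varphi_{\ell'/2}\,q_\ell+\varphi_{\ell'/2}T_{\ell'}F_1+WF_2 .
$$
Everywhere on the right-hand side, $q_\ell$ may be replaced by $\varphi_{\ell/2}q_\ell$. By \eqref{semi} and \eqref{gain},
$$
\|\varphi_{\ell'/2}q_\ell\|_\alpha+\|F_1\|_\alpha+\|F_2\|_\alpha\le CX_\ell,
$$
$$
\|F_1\|_0\le C\kappa'^{\,\alpha}X_\ell,\qquad\|F_2\|_0\le C\kappa_\ell^\alpha X_\ell\le C_L\kappa'^{\,\alpha}X_\ell .
$$
The operators $\varphi_{\ell'/2}T_{\ell'}$ and $W$ have norms at most $C$ and Lipschitz constants at most $C/\kappa'$. Lemma~\ref{mult}(iii) with $\theta=1$ gives $\|\varphi_{\ell'/2}T_{\ell'}F_1\|_\alpha\le CX_\ell$.

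The symbol $(1-\vartheta')G\varphi_\ell$ is smooth at scale $\ell$ with bounds $C_L$, by \eqref{z} at scale $\ell'$. Thus $|F_2|\le C_L[q_\ell]_\ell\le C_L$ by Lemma~\ref{local}(ii). Combining Lemmas~\ref{mult}(iii) and~\ref{rare} we get
$$
\|WF_2\|_\alpha\le CX_\ell+C_L\big(\theta^{-\alpha}\delta+\theta^{1-\alpha}\big)X_\ell+\theta^{-\alpha}C_{L,\delta}.
$$
Choose first $\theta$ and then $\delta$, both depending on $L$, so that the middle term is at most $X_\ell$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{avg}]
We may assume $C_0\ge2$. Fix $L$ with $C_0\le L^\epsilon$. From now on, constants may depend on $L$. Put $\ell_j=2L^j$, and define $k$ by $\ell_k\le R<\ell_{k+1}$. By Lemma~\ref{ind}, $X_{\ell_j}\le CR^\epsilon$ for $j\le k$.

We use the partition $1=(1-\varphi_2)+\sum_{j=0}^k\pi_j$, where $\pi_j=\varphi_{\ell_j}-\varphi_{\ell_{j+1}}$ for $j<k$ and $\pi_k=\varphi_{\ell_k}$. By \eqref{z}, the symbol $(1-\varphi_2)z^{-1}D^{s*}$ is bounded. Since $s\ge1$, we also have
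\begin{equation}\label{piece}
|\pi_jz^{-1}D^{s*}|\le C\ell_j^{2m-s}\min\{1,\ \kappa_{\ell_j}|\xi|/|a\cdot\xi|\}.
\end{equation}

First let $s=m$. Then $\|q_\infty\|_0\le C$, and by \eqref{step} and \eqref{gain} there holds $\|q_\infty-q_\ell\|_0\le C\kappa_\ell^\alpha X_\ell$. Write
$$
\pi_jU=\pi_jz^{-1}D^{m*}\big(\varphi_{\ell_j/2}\,q_{\ell_j}+(q_\infty-q_{\ell_j})\big).
$$
By \eqref{piece} and Lemma~\ref{mult}(ii), $\|\pi_jU\|_0\le C\ell_j^{m-(2m-1)\alpha}R^\epsilon$. Summation over $j$ proves the estimate.

Now let $s<m$, with $f$ normalized as above. Put $U^0=z^{-1}D^{s*}f$. By \eqref{piece} and Lemma~\ref{mult}(ii), $U^0$ satisfies the required bound. The difference $U-U^0$ solves \eqref{model} with the right-hand side $D^{m*}f^1$, where $f^1=\nu ZMf$ and $M=D^mz^{-1}D^{s*}$.

By \eqref{z}, $|M|\le CR^{m-s}$, so $\|f^1\|_\alpha\le CR^{m-s}$. The symbols $M(1-\varphi_2)$ and $\ell_j^{s-m}M\pi_j$ are uniformly smooth at the scales $2$ and $\ell_j$, respectively. By Lemma~\ref{local}, $|f^1|_\loc\le C\sum_j\ell_j^{m-s}\le CR^{m-s}$. It remains to apply the case $s=m$.
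\end{proof}

\section{Proof of the error estimate}\label{s:proof}

From now on $x$ and $t$ are measured in units of $h$. So the cells have size of order one, while the period and the final time equal $1/h$. Sums and integrals over a period are divided by its volume. Put
$$
\sigma=h,\qquad R=h^{-1/(2m)},\qquad Q=I-\Pi .
$$
By stability, we may assume $R\ge2$.

We call a periodic family of forms or functionals \emph{local} if its $j$-th member depends only on the values of the arguments in $O_j$, and the norms and the Lipschitz constants in $a$ are uniformly bounded. An operator is local if this holds for its values on the cells $K_j$. The radius of $O_j$ is enlarged by a constant whenever necessary.

\subsection{The scheme as a differential equation}

\begin{lemma}\label{E}
There is a local operator $E:V\to C^m$ such that $\Pi E=I$, $E=I$ on $P_p$, and $\|D^mEv\|\le C|v|_*$.
\end{lemma}
\begin{proof}
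Take a periodic smooth partition of unity $\{\phi_j\}$ with $\operatorname{supp}\phi_j\subset O_j$ and bounded derivatives. Start with $\sum_j\phi_jv_j$. In a ball inscribed in each $K_j$, add a fixed smooth nonnegative bump times a polynomial from $P_p$, chosen so that $Ev-v\perp P_p$ on $K_j$. The first two properties follow.

On $K_j$ we have $D^mEv=D^mE(v-v_j)$. Each cell meeting $O_j$ is joined to $K_j$ by a chain of touching cells of bounded length. This gives the inequality.
\end{proof}

The next lemma is a variant of the streamline test function of \cite{JP}.

\begin{lemma}\label{S}
There is a local operator $S:V\to V$ with bounded inverse such that $S=I$ on $P_p$ and $A(v,Sv)\ge c|v|_*^2$. Moreover, $A(u,Sv)-B(u,v)$ is a sum of local forms that vanish if $u\in P_p$ or $v\in P_p$.
\end{lemma}
\begin{proof}
In case (b) of Assumption~\ref{ass} take $S=I$. In case (a) define $S_1v\in V$ by
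$$
(S_1v,g)=\sum_{j\sim k}\int_{K_j}\big(a\cdot\nabla(v_j-v_k)\big)(g_j-g_k),\qquad g\in V,
$$
and put $S=I+\delta S_1$. By \eqref{B},
\begin{multline*}
A(u,S_1v)=\sum_{j\sim k}\int_{K_j}\big(a\cdot\nabla(u_j-u_k)\big)\big(a\cdot\nabla(v_j-v_k)\big)\\
+\sum_j\int_{\partial K_j}(a\cdot n)(u^{up}-u)S_1v+J(u,S_1v).
\end{multline*}
All terms vanish on $P_p$ in each argument. Denote the first sum for $u=v$ by $|v|_a^2$. Then $\|S_1v\|\le C|v|_a$, so the other terms are at most $CA(v,v)^{1/2}|v|_a$. For a small fixed $\delta$, the operator $S$ is invertible and $A(v,Sv)\ge c\,(A(v,v)+|v|_a^2)$.

Let $K_j$ and $K_k$ share a disc $\Gamma$ as in (a), and put $g=v_j-v_k$. Integration along $a$ and the equivalence of norms on $P_p$ give
$$
\|g\|_{L_2(K_j)}\le C\big(\|g\|_{L_2(\Gamma)}+\|a\cdot\nabla g\|_{L_2(K_j)}\big).
$$
Summing along the chains we get $|v|_*^2\le C(A(v,v)+|v|_a^2)$.
\end{proof}

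\begin{lemma}\label{C}
There is an operator $\Cc$ satisfying the assumptions of Section~\ref{s:avg} such that for $U,U'\in H^m$
\begin{multline}\label{ext}
(a\cdot\nabla U,U')+(\Cc D^mU,D^mU')\\=A(\Pi U,S\Pi U')+\big(D^m(U-E\Pi U),\,D^m(U'-E\Pi U')\big).
\end{multline}
\end{lemma}
\begin{proof}
The functions $U$ and $U'$ have no jumps, and $Q^2=Q$. Hence
$$
B(\Pi U,\Pi U')-(a\cdot\nabla U,U')=(QU,Q^*a\cdot\nabla U')-(Q^*a\cdot\nabla U,QU')+B(QU,QU').
$$
Here $Q=0$ on $P_p$ and $Q^*=0$ on $P_{p-1}$. By Lemmas~\ref{E} and~\ref{S}, the right-hand side of \eqref{ext} minus $(a\cdot\nabla U,U')$ is therefore a sum of local forms on $H^m(O_j)$ that vanish on $P_p$ in each argument.

By the Bramble--Hilbert lemma, $\|D^mU\|_{L_2(O_j)}$ is an equivalent norm on $H^m(O_j)/P_p$. So each of these forms is represented by an operator $\Cc_j$ on the closed subspace $D^mH^m(O_j)$ of $L_2(O_j)$. Extend $\Cc_j$ by zero to the orthogonal complement. Finally, with $u=\Pi U$,
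$$
(\Cc D^mU,D^mU)\ge c\|D^mEu\|^2+\|D^m(U-Eu)\|^2,
$$
which gives \eqref{coer}.
\end{proof}

\subsection{The corrector}

Let $0\le r\le m$. We say that a functional $\tau$ on $V$ has \emph{type $r$ and size $\beta$} if $\tau=\sum_j\tau_j$, where $\tau_j$ is a periodic family with two properties:
\begin{itemize}
\item each $\tau_j$ vanishes on $P_{r-1}$ (no condition for $r=0$);
\item the norm of $\tau_j$ with respect to $\|v\|_{L_2(O_j)}$ and its Lipschitz constant in $a$ are at most $C\beta$.
\end{itemize}
Thus $\tau$ is a divergence of order $r$. This property takes the place of the zero mean condition of \cite{BS}. Define the corrector $\chi=\chi[\tau]\in V$ by
$$
\sigma(\chi,v)_h+A(\chi,v)=\tau(v),\qquad v\in V .
$$

\begin{proposition}\label{corr}
Let $\tau$ have type $r$ and size $\beta$. Then
\begin{align}
\|\chi[\tau]\|&\le C\beta R^{2m-r}&&\text{for each }a\in\Omega,\label{each}\\
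\|\chi[\tau]\|_0&\le C\beta R^{m-r+1/2+\epsilon}&&\text{if }r\ge1.\label{mean}
\end{align}
In \eqref{each}, $\beta$ may be replaced by the root mean square of the norms of $\tau_j$.
\end{proposition}
\begin{proof}
The functionals $U'\mapsto\tau_j(S\Pi U')$ vanish on $P_{r-1}$. Representing them as in Lemma~\ref{C}, we get $\tau(S\Pi U')=(f,D^rU')$. Here $f$ is Lipschitz in $a$ and $\|f\|_\alpha+|f|_\loc\le C\beta$. Also $\|f\|$ is bounded by a constant times the root mean square of the norms of $\tau_j$.

Let $U$ solve \eqref{model} with the right-hand side $D^{r*}f$. Test this equation with $U'=ES^{-1}v$. By \eqref{ext},
$$
A(\Pi U,v)=\tau(v)-\sigma(U,ES^{-1}v).
$$
Thus $y=\chi-\Pi U$ satisfies $|\sigma(y,v)_h+A(y,v)|\le C\sigma\|U\|\,\|v\|$. Taking $v=y$ we get $\|\chi\|\le C\|U\|$. Now \eqref{mean} follows from Proposition~\ref{avg} with $\alpha$ close to $1/2$.

For \eqref{each}, use the energy inequality and interpolation:
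$$
\sigma\|U\|^2+c\|D^mU\|^2\le\|f\|\,\|D^rU\|\le CR^{m-r}\|f\|\,\big(\sigma^{1/2}\|U\|+\|D^mU\|\big).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\|w_0\|_{C^{p+3}}=1$ in the original variables. The function $\varepsilon=u-\Pi w$ satisfies $\varepsilon(0)=0$ and $(\varepsilon_t,v)_h+A(\varepsilon,v)=\tau(v)$, where
\begin{equation}\label{tau}
\tau(v)=\big((w_t,v)-(\Pi w_t,v)_h\big)+B(Qw,v)-J(\Pi w,v).
\end{equation}
The last two terms have type $m$. For $J$ this holds by definition. For DG, $B(Qw,v)$ is a sum of face integrals of $(a\cdot n)(Qw)^{up}[v]$. For EB, it equals $-(Qw,Q^*a\cdot\nabla v)$. The first term of \eqref{tau} vanishes for DG. For EB it has type $1$ by \eqref{mass}, and it is controlled by $\nabla w_t$.

For $k\le m+1$ and $t\le1/h$, the derivatives of $w=w_0(x-at)$ of order $k$ and their gradients in $a$ are $O(h^k)$. Therefore $\tau$ has type $s$ and size $h^m$, and $\partial_t\tau$ has type $s$ and size $h^{m+1}$.

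Let $\chi=\chi[\tau(t)]$. The difference $y=\varepsilon-\chi$ solves $(y_t,v)_h+A(y,v)=(\sigma\chi-\chi_t,v)_h$. By stability,
$$
\max_{t\le1/h}\|\varepsilon(t)\|\le C\|\chi(0)\|+C\int_0^{1/h}\big(h\|\chi\|+\|\chi_t\|\big)dt .
$$
Take the norm in $L_2(\Omega)$ and use Minkowski's inequality and \eqref{mean}. Since $\|Qw\|\le Ch^m$ and $h^mR^{m-s+1/2}=h^\gamma$, we get the first estimate. The second one follows from \eqref{each}, because $h^mR^{2m-s}=h^{\gamma_0}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $Y_n(a)$ be the sum over $k\in\mathbb Z^d$ of the errors for the data $\exp(2\pi ik\cdot x)$, taken with the weights $(1+|k|)^{-p-d-4}$. Then $\err_n\le CY_n\|w_0\|_{C^{p+d+4}}$. By Theorem~\ref{main}, $\|Y_n\|_{L_2(\Omega)}\le Ch_n^{\gamma-\epsilon/2}$. So $\sum_n(h_n^{\epsilon-\gamma}Y_n)^2$ is integrable and hence finite almost everywhere. Apply this to a sequence $\epsilon\to0$.
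\end{proof}

\section{Lower bounds}\label{s:lower}

In this section we prove Theorem~\ref{sharp}. In our units $w_0=\exp(2\pi ihx_2)$. The meshes are subdivisions of the squares $\Box_{kl}=(k,k+1)\times(l,l+1)$.

The subdivision is modulated by a real trigonometric polynomial $\psi$ with the frequencies $2\pi h(n_1,n_2)$, $1\le|n_1|,|n_2|\le N$. Here $N=\lfloor\mu R^{2m-1}\rfloor$ and $|\psi|\le c_0$, where $\mu$ and $c_0\le1/2$ are small constants. By Bernstein's inequality, $|\nabla\psi|\le C/R$. Denote
$$
F=\partial_1\partial_2^{s-1}(\psi w_0),
$$
and let $\tau$ be the functional \eqref{tau} at $t=0$.

\begin{lemma}\label{mesh}
For each such $\psi$ there is a mesh satisfying Assumption~\ref{ass}, with $C_*$ independent of $h,\mu,\psi$, on which
$$
\tau(v)=c(a)\,h^m(F,v)+\tau'(v).
$$
Here $|c(a)|\ge c>0$, $\|\chi[\tau']\|_0\le Ch^mR^{m-s}$, and $\|\chi[\tau']\|\le Ch^mR^{2m-s-1}$ for each $a\in\Omega$.
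\end{lemma}

\begin{proof}[Proof for DG]
Cut $\Box_{kl}$ into two rectangles by the line $x_2=l+\theta_{kl}$. Define $\theta_{kl}\in[1/8,3/8]$ by
$$
\theta_{kl}^{2m}+(1-\theta_{kl})^{2m}=g_0+\psi(k,l),\qquad g_0=(1/4)^{2m}+(3/4)^{2m}.
$$
This is possible for a small $c_0$, and $|\theta_{kl}-\theta_{k-1,l}|\le C/R$. Condition (a) holds because $a_1,a_2\ge c$.

In the column $k<x_1<k+1$ let $\omega=\omega_k(x_2)$ be the error of the Radau projection of $w_0$. That is, on each rectangle $w_0-\omega$ is a polynomial in $x_2$ of degree at most $p$, $\omega\perp P_{p-1}$, and $\omega=0$ on the upper side. Then $\tau=B(\omega,\cdot)+A(Qw_0-\omega,\cdot)$. Here $Qw_0-\omega\in V$ is $O(h^m)$, so the corrector of the second term is $O(h^m)$.

In $B(\omega,v)$ all terms with $a_2$ vanish. Integration in $x_1$ leaves
$$
B(\omega,v)=a_1\sum_{k,l}\int_l^{l+1}(\omega_k-\omega_{k-1})\,v(k+0,x_2)\,dx_2 .
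$$
On a rectangle of height $\theta$ with the lower side $x_2=y_0$ we have
$$
\omega=\frac{\partial_2^mw_0(l)}{m!}\,\theta^m\,\mathcal R\Big(\frac{x_2-y_0}{\theta}\Big)+O(h^{m+1}).
$$
The polynomial $\mathcal R$ is a nonzero multiple of the difference of the Legendre polynomials of degrees $m$ and $p$ on $(0,1)$. So its $p$-th moment is not zero.

Put $H=(g_0+\psi)w_0$ and $H_{kl}=\int_l^{l+1}H(k+1,x_2)\,dx_2$. The expansion of $\omega$ shows that $\|\omega_k-\omega_{k-1}\|_{L_1(l,l+1)}\le Ch^m/R$ and
$$
\mu_{kl}:=\int_l^{l+1}\omega_k\,\frac{(x_2-l)^p}{p!}\,dx_2=c_p\,h^mH_{kl}+O(h^m/R),\qquad c_p\ne0 .
$$
Let $I_{kl}(v)=\int_{\Box_{kl}}\partial_2^pEv$. For $v\in P_p$ this is the constant $\partial_2^pv$. Write $\equiv$ for the equality modulo functionals of type $m$ and size $h^m/R$. Then
\begin{align*}
B(\omega,v)&\equiv a_1\sum(\mu_{kl}-\mu_{k-1,l})\,I_{kl}=a_1\sum\mu_{kl}\,(I_{kl}-I_{k+1,l})\\
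&\equiv a_1c_ph^m\sum H_{kl}\,(I_{kl}-I_{k+1,l})=a_1c_ph^m\sum I_{kl}\int_{\Box_{kl}}\partial_1H\\
&\equiv a_1c_ph^m(\partial_1H,\partial_2^pEv)=(-1)^pa_1c_ph^m(F,Ev)\\
&\equiv(-1)^pa_1c_ph^m(F,v).
\end{align*}
Indeed, at each sign $\equiv$ the terms with the same $k,l$ agree on $P_p$ and differ by $O(h^m/R)$ in norm. The bounds for $\tau'$ follow from Proposition~\ref{corr}.
\end{proof}

\begin{proof}[Proof for EB]
Cut each square by a diagonal. Let $\varsigma(x)=\pm1$ be the slope of the diagonal in the square containing $x$. Put $\bar\psi(x)=\psi(x_1,\lfloor x_2\rfloor)$ and $\Sigma(x)=\int_0^{x_1}(\varsigma-\bar\psi)\,dx_1'$.

Choose the diagonals in each row from left to right. Take $\varsigma=-1$ if $\Sigma>0$ on the left side of the square, and $\varsigma=1$ otherwise. Then $|\Sigma|\le3/2$ for integer $x_1$. Since $\psi$ has zero mean in $x_1$ and $1/h$ is even, the value of $\Sigma$ at $x_1=1/h$ is an even integer. So it is zero, and $\Sigma$ is bounded and periodic.

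Now let $\equiv$ denote the equality modulo sums of functionals of type $2$ and size $h^2$, of type $1$ and size $h^2/R$, and of type $0$ and size $h^3$. By Proposition~\ref{corr}, all of them satisfy the bounds stated for $\tau'$.

For a linear function $v$, the sum of $\int_{K_j}x_2\,(v-\bar v_j)$ over the two triangles of a square equals $(\varsigma\,\partial_1v+2\,\partial_2v)/36$. By \eqref{mass} and Taylor's formula,
$$
\tau(v)\equiv3a_2\sum_j\int_{K_j}\partial_2w_0\,(v-\bar v_j)\equiv\frac{a_2}{12}\big(\partial_2^2w_0,\ \varsigma\,\partial_1Ev+2\,\partial_2Ev\big).
$$
After integration by parts, the term with $\partial_2Ev$ has type $0$ and size $h^3$. In the other term substitute $\varsigma=\psi+(\bar\psi-\psi)+\partial_1\Sigma$. The second summand gives a functional of type $1$ and size $h^2/R$. The third gives a multiple of $(\Sigma\,\partial_2^2w_0,\partial_1^2Ev)$, which has type $2$ and size $h^2$. Hence
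$$
\tau(v)\equiv\frac{\pi^2a_2}{3}\,h^2(F,Ev)\equiv\frac{\pi^2a_2}{3}\,h^2(F,v).\qedhere
$$
\end{proof}

\begin{lemma}\label{resp}
Let $\Phi=(\sigma+a\cdot\nabla)^{-1}F$. If $\mu$ is small enough, then on these meshes $\|\chi[(F,\cdot)]\|\ge\|\Phi\|/2$ for each $a\in\Omega$.
\end{lemma}
\begin{proof}
The difference $\chi[(F,\cdot)]-\Pi\Phi$ is the corrector of
$$
\sigma\big((\Phi,v)-(\Pi\Phi,v)_h\big)+B(Q\Phi,v)-J(\Pi\Phi,v).
$$
The first term is at most $C\sigma\|\nabla\Phi\|\,\|v\|$. The others have type $m$, and the root mean square of their local norms is at most $C\|D^m\Phi\|$. The frequencies of $\Phi$ are at most $C\mu/R$. By \eqref{each},
$$
\|\chi[(F,\cdot)]-\Phi\|\le C\big(\|\nabla\Phi\|+R^m\|D^m\Phi\|\big)\le C\mu\|\Phi\| .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
At time $t$, the functional \eqref{tau} equals $e^{-2\pi i\sigma a_2t}\tau$. Hence $\varepsilon(t+1/\sigma)-e^{-2\pi ia_2}\varepsilon(t)$ solves the homogeneous scheme with the initial value $\varepsilon(1/\sigma)$. So $\|\varepsilon(t)\|\le C(1+\sigma t)(\err(a)+h^m)$ for all $t\ge0$. The Laplace transform gives
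$$
\chi[\tau]=(1+2\pi ia_2)\,\sigma\int_0^\infty e^{-\sigma t}\varepsilon(t)\,dt .
$$
Together with Lemmas~\ref{mesh} and~\ref{resp}, this yields
\begin{equation}\label{low}
\err(a)\ge c\,h^m\|\Phi\|-C\|\chi[\tau']\|-Ch^m .
\end{equation}

For each $a\in\Omega$ and large $N$, there are at least $cN$ integer pairs $(n_1,n_2)$ with $cN\le|n_1|,|n_2|\le N$ and $|a_1n_1+a_2n_2|\le C$. If $\psi$ has the Fourier coefficient $\hat\psi$ at such a pair, then the corresponding coefficient of $\Phi$ is at least $cR^{2m-s}|\hat\psi|$ in modulus.

To prove statement 2, take $\psi=c_0\cos2\pi h(n_1x_1+n_2x_2)$ with one of these pairs. Then $h^m\|\Phi\|\ge ch^{\gamma_0}$, and the other terms in \eqref{low} are $O(h^{\gamma_0}/R)$.

To prove statement 1, use the Rudin--Shapiro signs $r_k=\pm1$. They satisfy $|\sum_{k=1}^Nr_ke^{ikt}|\le5\sqrt N$ for all $N$ and $t$ \cite{Ru}. Put
$$
\psi=\frac{c_0}{25N}\sum_{k,l=1}^Nr_kr_l\cos(2\pi hkx_1)\cos(2\pi hlx_2).
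$$
Then $|\psi|\le c_0$, and all its coefficients have modulus $c_0/(100N)$. For every $a\in\Omega$ we get
$$
h^m\|\Phi\|\ge c\,h^mR^{2m-s}N^{-1/2}\ge c\,h^\gamma .
$$
By Lemma~\ref{mesh}, the other terms in \eqref{low} are $O(h^\gamma R^{-1/2})$ in $L_2(\Omega)$. By Chebyshev's inequality, $\err(a)\ge ch^\gamma$ outside a set of measure $O(1/R)$. For $h=2^{-n}$ these measures are summable, and the Borel--Cantelli lemma completes the proof.
\end{proof}

\section{Conclusion}

Under a local damping condition, a geometrically refined sequence of meshes can produce the worst-case order only for a null set of velocities. For almost all velocities the order is higher by at least $1/2-1/(4p+4)$, and this gain is sharp. For DG the remaining distance to $p+1$ is $1/(4p+4)$, which is consistent with the nearly optimal orders seen in computations.

The results concern semi-discrete schemes for the scalar equation with a constant velocity and periodic data. They do not cover schemes with a least-squares reconstruction, for which the energy inequality used here is not available. Nor do they cover the unpenalized upwind scheme on meshes with long walls of faces nearly parallel to the flow, where Assumption~\ref{ass} fails. We do not know the generic order in that case, or whether $\epsilon$ can be removed from Theorem~\ref{main}.

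\appendix
\section{Damping on barycentric control volumes}\label{s:dual}

Take a conforming shape-regular quasi-uniform simplicial mesh with the hat functions $\lambda_j$. The control volume of the node $x_j$ is $K_j=\{x:\lambda_j(x)=\max_k\lambda_k(x)\}$. It consists of a bounded number of simplices of the barycentric subdivision. So these volumes form a mesh in the sense of Section~\ref{s:schemes}.

\begin{lemma}
For each $\Omega$, this mesh satisfies condition (a) of Assumption~\ref{ass}. The constant depends only on $d$, $\Omega$ and the regularity of the simplicial mesh.
\end{lemma}
\begin{proof}
If two control volumes touch, then their nodes are vertices of one simplex $e$. For any two vertices $j,k$ of $e$, the set $K_j\cap K_k\cap e$ contains a flat disc of radius $ch$. Its normal is parallel to $\nabla(\lambda_j-\lambda_k)$. Put $\beta_j=h\,a\cdot\nabla\lambda_j$ on $e$. Then $|a\cdot n|\ge c|\beta_j-\beta_k|$ on this disc.

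We have $\sum_j\beta_j=0$ and $ha=\sum_j\beta_j(x_j-x_k)$, so $\max\beta-\min\beta\ge c|a|$. Each $\beta_j$ differs from $\max\beta$ or from $\min\beta$ by at least half of this amount. Thus each vertex is joined by a transversal disc to one of two extremal vertices, and these two are joined to each other. This gives a chain of at most four cells.
\end{proof}

\end{document}
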